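\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\newcommand\fg{\mathfrak g}
\newcommand\ff{\mathfrak f}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\fo{\mathfrak o}
\newcommand\ft{\mathfrak t}
\newcommand\LL{\mathcal L}
\newcommand\ZZ{\mathcal Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\ad{\operatorname{ad}}
\newcommand\ini{\operatorname{in}}
\newcommand\wt{\operatorname{wt}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\begin{document}
\title[Integrability of SR-structures of arbitrary rank]{On integrability of sub-Riemannian structures of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a sub-Riemannian geodesic flow of rank $r$ is Liouville integrable, with integrals polynomial in momenta of any degree, then all layers of the symbol have dimension bounded by a quadratic function of $r$. The bound $r(r-1)/2$ for the even layers is sharp. For $r\ge3$ we classify, in all steps, the integrable Carnot groups with free second layer: they are the quotients of one graded algebra of loops attached to the round sphere $S^r$. Consequently, a generic distribution of rank $r\ge3$ in dimension greater than $r(r+1)/2$ carries no integrable metric, even locally.
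\end{abstract}

\section*{Introduction}

Let $\Delta$ be a bracket-generating distribution of rank $r\ge2$ on a manifold $M$ of dimension $D$. A scalar product on $\Delta$ makes it a sub-Riemannian (SR) structure. The normal geodesics are governed by the Hamiltonian $H=\frac12\sum X_i^2$ on $T^*M$, where $X_1,\dots,X_r$ is an orthonormal frame of $\Delta$. We call the structure \emph{integrable} if there are $D$ functions, independent almost everywhere, that commute with $H$ and with each other. These integrals are assumed to be either polynomial in momenta with smooth coefficients, or real-analytic near the zero section. Their degrees are not restricted.

The infinitesimal model of an SR-structure at a regular point is a Carnot group. Its Lie algebra, the \emph{symbol}, is graded, $\fg=\fg_1\oplus\dots\oplus\fg_s$, and is generated by the Euclidean space $V=\fg_1$. Montgomery, Shapiro and Stolin \cite{MSS} found the first non-integrable Carnot group, and expected generic groups of step $s>2$ to behave in the same way. Kruglikov, Vollmer and Lukes-Gerakopoulos \cite{KVL} studied rank 2 groups with growth vectors $(2,3,5,6)$, $(2,3,5,7)$, $(2,3,5,8)$. They excluded the missing integral up to degree 5 or 6 by exact computation, and asked how integrability is related to symmetry. Chaos was observed numerically in \cite{Sa,KVL,BBKM}, the last paper including the free group with growth vector $(3,6,14)$. Lokutsievskiy and Sachkov \cite{LS} proved non-integrability of the free Carnot groups of step at least 4. Several integrable families are given in \cite{BLP}.

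These results concern particular groups with particular metrics. In this paper we ask which distributions admit an integrable metric at all. We do not fix the rank or the step, and we do not assume homogeneity.

Our first answer is that such distributions grow slowly. For every integrable SR-structure we prove (Theorem~\ref{Tgrowth})
$$
\dim\fg_k\le\frac{r(r-1)}2\ \ (k\text{ even}),\qquad
\dim\fg_k\le\frac{(r-1)(r+2)}2\ \ (k\text{ odd}).
$$
Thus the growth vector is at most linear, whereas for a generic distribution it is exponential. The first bound is attained for all $r$ and all even $k$. It is attained by the truncations of a graded algebra $\fl$ of loops in $\mathfrak{so}(r+1)$, which are integrable (Theorem~\ref{Tloop}).

The second answer is a classification. Let $r\ge3$ and let the second layer be free, that is, $\fg_2=\Lambda^2V$. This is the generic situation in step $s\ge3$. Then the Carnot group is integrable if and only if
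$$
[X,[Y,Z]]=0\quad\text{for all pairwise orthogonal }X,Y,Z\in V,
$$
and this holds exactly when $\fg$ is a quotient of $\fl$ (Theorem~\ref{Tclass}).

In Section~\ref{S7} we deduce that a generic distribution with $r\ge3$, $D>r(r+1)/2$, or with $r=2$, $D\ge7$, has no integrable metric on any open set. This confirms the expectation of \cite{MSS} for the symbols of these distributions. It differs in nature from the Riemannian theorem of \cite{KM}, where it is the metric that is generic. We also show that in each rank $r\neq2,4$ and each step exactly one maximally symmetric Carnot group is integrable.

The proofs rest on a lemma of Ziglin \cite{Zi}, the Galois obstruction of Morales-Ruiz and Ramis \cite{MR}, and the convergence theorem of Zung \cite{Zu}. We explain their use in Sections~\ref{S1} and \ref{S3}. The key to the growth bound is that abnormal straight lines obstruct integrability, through a condition on brackets in which the metric does not appear (Theorem~\ref{Tline}). No computer calculation is involved.

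We do not classify the integrable groups whose second layer is not free, and we do not know the optimal bound for odd layers when $r\ge3$. Of the three Hamiltonians in Theorems 1--3 of \cite{KVL}, those in dimensions 7 and 8 are settled here in all degrees. The parabolic one in dimension 6 is not covered.

\section{Symbols, integrals and initial forms}\label{S1}

\subsection{\sl Carnot groups.}
Put $\Delta_1=\Delta$ and $\Delta_{k+1}=\Delta_k+[\Delta,\Delta_k]$. A point is \emph{regular} if the ranks of all $\Delta_k$ are constant near it. The symbol at such a point has layers $\fg_k=\Delta_k/\Delta_{k-1}$. Let $G$ be the corresponding simply connected group with its left-invariant SR-structure. For $Z\in\fg$ let $\omega_Z$ be the left-invariant linear function on $T^*G$ given by $Z$. In the left trivialization $T^*G=G\times\fg^*$ the geodesic equations read
\begin{equation}\label{Euler}
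\dot x=x\cdot u,\qquad \dot p(Z)=p([u,Z])\quad(Z\in\fg),
\end{equation}
where $u\in V$ is defined by $\la u,Y\ra=p(Y)$ for $Y\in V$. In exponential coordinates $H$ is a polynomial, so it extends to $\C^{2D}$. Scalar products are always extended to complex vectors bilinearly.

We call a polynomial Hamiltonian on $\C^{2D}$ \emph{polynomially integrable} if $D$ algebraically independent polynomials commute with it and with each other. We apply the same term to $G$.

\subsection{\sl Initial forms.}
Give the canonical coordinates integer weights such that $\wt x_j+\wt p_j$ does not depend on $j$. Let $\ini F$ denote the non-zero component of $F$ of lowest weight. We allow $F$ to be a polynomial or, if all weights are positive, a formal power series. In both cases $\ini F$ is a polynomial, and $\{F,F'\}=0$ implies $\{\ini F,\ini F'\}=0$.

\begin{lemma}[Ziglin]\label{LZ}
If $dI_1\wedge\dots\wedge dI_D\neq0$, then some $D$ polynomials in $I_1,\dots,I_D$ have algebraically independent initial forms. Hence, if the $I_j$ commute with $H$ and with each other, then $\ini H$ is polynomially integrable.
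\end{lemma}

The proof, in the generality needed here, is recalled in Appendix~\ref{A}.

\begin{lemma}\label{Lcone}
If an SR-structure is integrable, then the Carnot group of its symbol is polynomially integrable at every point of an open dense set.
\end{lemma}

\begin{proof}
For $x$ in an open dense set of regular points, the form $dI_1\wedge\dots\wedge dI_D$ has non-zero Taylor series at the zero covector over $x$. Take privileged coordinates at $x$, with weights $w_j\in\{1,\dots,s\}$. They can be chosen so that each $X_i$ equals the corresponding left-invariant field on $G$, in exponential coordinates, plus terms of higher weight \cite{Be}. Put $\wt x_j=w_j$ and $\wt p_j=s+1-w_j$. All these weights are positive, and $\ini H$ is the Hamiltonian of $G$. Now apply Lemma~\ref{LZ} to the Taylor series of the integrals.
\end{proof}

\subsection{\sl Contractions.}\label{S1.3}
Let a nilpotent Lie algebra have a basis $e_j$ with integer weights $w_j$, such that $c_{ij}^k=0$ unless $w_k\ge w_i+w_j$. Retaining only the structure constants with $w_k=w_i+w_j$ gives the contracted algebra $\hat\fg$. In exponential coordinates $\omega_Z=p\bigl(\sum_nb_n\ad_x^nZ\bigr)$, where the $b_n$ are universal constants and $b_0=1$. So for $\wt x_j=-w_j$ and $\wt p_j=w_j$ we have
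\begin{equation}\label{contr}
\ini\omega_{e_j}=\hat\omega_{e_j},
\end{equation}
where the right-hand side refers to $\hat\fg$.

\section{Integrable SR-structures of every rank and step}\label{S2}

Write $\fo=\mathfrak{so}(r+1)=\fk\oplus V$, where $\fk=\mathfrak{so}(r)=[V,V]\simeq\Lambda^2V$ and
\begin{equation}\label{sphere}
[X,[Y,Z]]=\la X,Z\ra Y-\la X,Y\ra Z\qquad(X,Y,Z\in V).
\end{equation}
The scalar product of $V$ extends to an invariant one on $\fo$. Let $\LL\subset\fo[t,t^{-1}]$ consist of the Laurent polynomials with odd coefficients in $V$ and even coefficients in $\fk$. Subscripts such as $>0$ denote truncation by degree. The algebra
$$
\fl=\LL_{>0}=Vt\oplus\fk\,t^2\oplus Vt^3\oplus\fk\,t^4\oplus\dots
$$
is generated by $Vt\simeq V$. For $r=2$ it is one of the narrow algebras studied in \cite{Mi}. Its truncations of steps 2 to 5 are then the Heisenberg, Cartan, elliptic $(2,3,5,6)$ and $(2,3,5,6,8)$ algebras, which are integrated in \cite{KVL}.

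\begin{theorem}\label{Tloop}
Let $r\ge2$, and let $J\subset\fl_{\ge3}$ be a graded ideal of $\fl$ of finite codimension. Then the Carnot group of $\fg=\fl/J$ is integrable, with integrals polynomial in exponential coordinates and momenta.
\end{theorem}

The commuting functions come from the classical Adler--Kostant--Symes scheme, see \cite{Se}. What has to be proved is that there are enough of them on every quotient, where the leading coefficient of the Lax matrix may be singular.

\begin{proof}
Pair Laurent polynomials by the constant term of their scalar product. Then $\fg^*=J^\perp$ consists of elements
$$
L=p_1t^{-1}+p_2t^{-2}+\dots+p_st^{-s},
$$
in which $p_1\in V$ and $p_2\in\fk$ are arbitrary. The tangent vectors to the coadjoint orbit of $L$ are $[\xi,L]_{<0}$ with $\xi\in\fl$. By the Adler--Kostant--Symes theorem, the coefficients of $P(L(t))$ Poisson commute, where $P$ runs over the invariant polynomials of $\fo$. One of these coefficients is $2H=|p_1|^2$. We show that, for a dense set of real $L$, their Hamiltonian vectors span a Lagrangian subspace of the tangent space to the orbit.

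\emph{Step 1: generic conditions.} Let $\ell$ be the rank of $\fo$, and fix $p_3,\dots,p_s$. The following hold for $(p_1,p_2)$ outside a proper algebraic set.
\begin{itemize}
\item[(a)] $L(t)$ is regular in $\fo_\C$ for all $t\in\C^*$.
\item[(b)] $p_1\ne0$, and the component $p_2^0$ of $p_2$ in the centralizer $\fk^0\simeq\mathfrak{so}(r-1)$ of $p_1$ in $\fk$ is regular in $\fk^0$. Its centralizer $\ft\subset\fk^0$ then has dimension $\ell-1$.
\item[(c)] Each eigenvalue of $\ad L(t)$ that is not identically zero is unbounded as $t\to0$.
\end{itemize}
Condition (b) is clearly generic. For each $t\neq0$ the map $(p_1,p_2)\mapsto L(t)$ is an affine bijection onto $\fo_\C$, and the non-regular elements have codimension 3. This gives (a).

For (c), let $\delta$ be the discriminant of $\fo$. Normalize the polynomials $(p_1,p_2)\mapsto\delta(L(t))$ to unit norm, and let $\delta_0\ne0$ be their limit along some real sequence $t\to0$. If (c) fails, then $L(t)$ stays at a bounded distance from $\{\delta=0\}$ for real $t\to0$. Hence $(p_1,p_2)$ is within $O(t)$ of a zero of the normalized polynomial, and so $\delta_0(p_1,p_2)=0$.

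\emph{Step 2: the centralizer.} Fix such an $L$, and complexify all vector spaces. Let $\ZZ$ be the centralizer of $L$ in $\fo[t,t^{-1}]$, and put $\ZZ_0=\ZZ\cap\LL$. Since $\fo[t,t^{-1}]=\LL\oplus t\LL$, we have $\ZZ=\ZZ_0\oplus t\ZZ_0$. At a regular element of $\fo$, the gradients of the basic invariants $P_1,\dots,P_\ell$ form a basis of the centralizer \cite{Ko}. By (a), the $\nabla P_i(L)$ therefore form a basis of $\ZZ$ over $\C[t,t^{-1}]$. So the Hamiltonian vectors of our functions span the space of all
\begin{equation}\label{span}
[N_{>0},L]=-[N_{\le0},L],\qquad N\in\ZZ_0.
\end{equation}

\emph{Step 3: two claims.} For $\eta,\zeta\in\LL$ we claim that
\begin{align}
[\eta,L]\in\LL_{<0}&\ \Longrightarrow\ \eta\in\LL_{\le0}+\ZZ_0,\label{cl1}\\
[\zeta,L]\in\LL_{\ge0}&\ \Longrightarrow\ \zeta\in\LL_{>0}+\ZZ_0.\label{cl2}
\end{align}
In \eqref{cl1} let $\eta_kt^k$, $k\ge1$, be the top term of $\eta$. Then $[\eta_k,p_1]=0$. If $k$ is odd, this means $\eta_k\in\C p_1$. If $k$ is even, then $\eta_k\in\fk^0$ and also $[\eta_{k-1},p_1]+[\eta_k,p_2]=0$. Projecting the last equation to $\fk^0$ gives $[\eta_k,p_2^0]=0$, so $\eta_k\in\ft$.

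This applies in particular to elements of $\ZZ_0$, which may be multiplied by powers of $t^2$. The top coefficients of a submodule of rank $\ell$ form a space of dimension $\ell$. Hence the top coefficients of $\ZZ_0$ span all of $\C p_1\oplus\ft$. We can therefore lower $k$ by subtracting an element of $\ZZ_0$, and \eqref{cl1} follows by induction.

For real $t$ the operator $\ad L(t)$ is skew-Hermitian. By Rellich's theorem \cite[II.6]{Ka}, it has an eigenbasis that is holomorphic and invertible at $t=0$. By (c), its non-zero eigenvalues have poles there. So in \eqref{cl2} the element $\zeta$ equals, up to $O(t)$, a combination of the $\nabla P_i(L)$ with meromorphic coefficients. Truncating these coefficients and projecting to $\LL$ proves \eqref{cl2}.

\emph{Step 4: completeness.} Let a tangent vector $\delta L=[\xi,L]_{<0}$ be annihilated by the differentials of all our functions. Then $\delta L(t)$ is orthogonal to the centralizer of $L(t)$, so it lies in the image of $\ad L(t)$, for every $t\in\C^*$. As the rank is constant on $\C^*$, we get $\delta L=[\eta,L]$ for some $\eta\in\LL$. By \eqref{cl1} we may take $\eta\in\LL_{\le0}$. Then $[\xi-\eta,L]\in\LL_{\ge0}$, and \eqref{cl2} gives $\eta=-N_{\le0}$ with $N\in\ZZ_0$. Thus $\delta L$ belongs to the isotropic space \eqref{span}, which is therefore Lagrangian.

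\emph{Step 5: lifting to $T^*G$.} This is the usual construction \cite{MF}. Let generic orbits have dimension $2d$, and choose $d$ of our functions that are independent on them. Since $\fg$ is nilpotent, it has $D-2d$ independent polynomial Casimirs \cite{Di}. Take the Casimirs together with the left-invariant and the right-invariant extensions of the $d$ functions. These $D$ polynomials commute with $H$ and with each other. They are independent, because at a generic point the differentials of left-invariant and of right-invariant functions have only the differentials of Casimirs in common.
\end{proof}

\section{Method: two tests valid in all degrees}\label{S3}

The method of \cite{KVL} examines one degree at a time. We use instead two necessary conditions for polynomial integrability. Both can be checked on a small subsystem, and this is why the dimension of the group will play no role.

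\subsection{\sl Polynomial trajectories.}
The first test is the Morales-Ruiz--Ramis theorem \cite{MR} in a case where it becomes explicit. The variational equation has an irregular singularity at infinity, so we include the argument. For the Galois theory used, see \cite{PS}.

\begin{lemma}\label{Lgal}
Let $H$ be polynomially integrable, and let $\gamma(t)$ be a trajectory polynomial in $t$. Then the variational equation along $\gamma$ has a basis of solutions of the form $e^{q(t)}P(t)$, where $q$ is a polynomial and $P$ is a polynomial vector.
\end{lemma}

\begin{proof}
Let $\Phi(t)$ be the fundamental matrix with $\Phi(0)=1$. It is entire and symplectic. Let $\Gamma\subset\operatorname{Sp}(2D,\C)$ be its Galois group over $\C(t)$. For a polynomial integral $I$, let $I^t$ be the lowest non-zero term of its Taylor expansion at $\gamma(t)$. Then $I^t(\Phi(t)v)=I^0(v)$, and the coefficients of $I^t$ are polynomial in $t$. So $I^0$ is $\Gamma$-invariant.

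By Lemma~\ref{LZ} with all weights equal to 1, there are $D$ independent commuting invariants of this kind. The Lie algebra of $\Gamma$ consists of quadratic Hamiltonians that commute with them. Their vector fields are tangent to a Lagrangian foliation, so this Lie algebra is abelian.

The Picard--Vessiot field consists of meromorphic functions on $\C$. Such a function is rational if it is algebraic over $\C(t)$, so $\Gamma$ is connected. It is also rational if its derivative is rational, so $\Gamma$ has no quotient isomorphic to $(\C,+)$. Hence $\Gamma$ is a torus, and there is a basis of solutions that are eigenvectors of $\Gamma$. The non-zero components of such a solution are entire, and have rational ratios and rational logarithmic derivatives. This gives the stated form.
\end{proof}

\subsection{\sl Centre manifolds.}
Zung \cite[Theorem 1.1]{Zu} proved the following. If a holomorphic Hamiltonian is Liouville integrable by holomorphic integrals near an equilibrium, then in suitable holomorphic symplectic coordinates it commutes with the semisimple part of its quadratic part. No non-degeneracy or non-resonance is required.

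\begin{lemma}\label{Lcm}
Let $H$ be polynomially integrable, let $z$ be an equilibrium, and let $\Sigma\ni z$ be an invariant complex submanifold. Suppose that a holomorphic submersion $\pi:\Sigma\to\Sigma'$ maps the Hamiltonian field to a field $W$. Then $W$ has a holomorphic invariant submanifold through $\pi(z)$, tangent there to the generalized kernel of the linearization of $W$. It contains every germ at $\pi(z)$ of a submanifold of zeros of $W$.
\end{lemma}

\begin{proof}
Let $S$ be the linear Hamiltonian field of the semisimple part, in Zung's coordinates. On each algebra of finite jets at $z$, the derivation $S$ is the semisimple part of the derivation $\{H,\cdot\}$, and hence is a polynomial in it. So $S$ preserves the ideal of $\Sigma$. On $\Sigma$ it preserves the subalgebra of formal series pulled back by $\pi$. Being holomorphic, $S$ thus projects to a holomorphic field $S'$ on $\Sigma'$, which acts on jets at $\pi(z)$ as the semisimple part of $W$.

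In suitable formal coordinates $S'$ is linear and diagonal. So the ideal generated by its components defines a submanifold tangent to the generalized kernel, first formally and therefore also holomorphically. This submanifold is invariant because $[W,S']=0$. Finally, if $W$ vanishes on a submanifold through $\pi(z)$, then so does its semisimple part.
\end{proof}

\section{Non-integrability along horizontal lines}\label{S4}

For $X\in V$ put $\fm_X=\sum_{k\ge0}\ad_X^kV\subset\fg$. The covectors annihilating $\fm_X$ are the abnormal lifts of the line $\exp(tX)$.

\begin{theorem}\label{Tline}
If a Carnot group is polynomially integrable, then for every $X\in V$
\begin{equation}\label{line}
[X,[\fm_X,\fm_X]]\subset[X,\fm_X].
\end{equation}
\end{theorem}

\begin{proof}
Suppose that \eqref{line} fails for some $X$. We may assume $|X|=1$. Write $\fm=\fm_X$, and $Y_j=\ad_X^jY$ for $Y\in V$.

\emph{Step 1: choice of a trajectory.} Both sides of \eqref{line} are graded. So some homogeneous real covector $\lambda$ vanishes on $[X,\fm]$ but not on $[X,[\fm,\fm]]$. The covectors $\lambda\circ\ad_X^j$ also vanish on $[X,\fm]$. Replacing $\lambda$ by a suitable one of them, we may assume that $\mu=\lambda\circ\ad_X$ satisfies
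$$
\mu|_{[\fm,\fm]}\neq0,\qquad(\mu\circ\ad_X)|_{[\fm,\fm]}=0.
$$
Let $\lambda$ have degree $d+2$, so that $d\ge1$. Define real operators $A,B$ on $V$ by
$$
\la AY,Z\ra=\mu([Y,Z_{d-1}]),\qquad\la BY,Z\ra=\lambda([Y,Z_d]).
$$
Since $\mu$ is $\ad_X$-invariant on $[\fm,\fm]$, we have $\mu([Y_i,Z_j])=(-1)^i\la AY,Z\ra$ for $i+j=d-1$. It follows that $A\ne0$ and $A^T=(-1)^dA$. In particular, $A$ has a non-zero eigenvalue. If $d=1$, the Jacobi identity also gives $A=B-B^T$.

Extend $\la X,\cdot\ra$ by zero to $\fg_{\ge2}$, and put
$$
x(t)=\exp(tX),\qquad p(t)=(\la X,\cdot\ra+\lambda)\circ e^{t\ad_X}.
$$
This is a polynomial solution of \eqref{Euler} with $u=X$. On $[\fm,\fm]$ we have $p(t)=\lambda+t\mu$.

\emph{Step 2: the variational equation.} For a variation $(\delta x,\delta p)$, let $\xi$ be the $V$-component of $\delta x$ in exponential coordinates. Define $y_j\in V_\C$ by $\la y_j,Z\ra=\delta p(Z_j)$, so that $y_0=\delta u$. Linearizing \eqref{Euler}, we get
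\begin{equation}\label{VE}
\dot\xi=y_0,\qquad\dot y_j=y_{j+1}+\delta_{j,d-1}\,tAy_0+\delta_{j,d}\,By_0 .
\end{equation}
The initial values of the $y_j$ can be chosen freely in the spaces $E_j=(\ker\ad_X^j|_{V_\C})^\perp$. These spaces decrease, they vanish for large $j$, and $\operatorname{im}A\subset E_{d-1}$.

\emph{Step 3: a rapidly growing solution.} Consider the solutions with $y_j=0$ for $j>d$. On a ray in the $t$-plane put $y_j=t^{j/d}z_j$ and $\tau=\frac d{d+1}t^{1+1/d}$. Then $dz/d\tau=(\mathcal A+O(\tau^{-1}))z$ on $E_0\oplus\dots\oplus E_d$, where
$$
\mathcal A(z_0,\dots,z_d)=(z_1,\dots,z_{d-1},\,z_d+Az_0,\,0).
$$
If $Aw=\kappa^dw\ne0$, then $(w,\kappa w,\dots,\kappa^{d-1}w,0)$ lies in this space and is an eigenvector of $\mathcal A$ with eigenvalue $\kappa$. Choose the ray so that $\kappa\tau>0$. By Perron's theorem \cite[Ch.~X]{Ha}, the real part of each eigenvalue of the limit matrix of an asymptotically constant system is the Lyapunov exponent of some solution. So some solution grows along the ray like $\exp(c|t|^{1+1/d})$ with $c>0$.

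Hence one of the solutions $e^qP$ of Lemma~\ref{Lgal} has $\deg q\ge2$ and has some $y_j\ne0$. By \eqref{VE}, the functions $y_j$ with $j>d$ and the function $y_d-B\xi$ are polynomials. They are also polynomial multiples of $e^q$, so they vanish. Therefore
\begin{equation}\label{Jac}
\xi^{(d+1)}=tA\dot\xi+B\xi .
\end{equation}
Moreover $\xi\ne0$, since otherwise all the $y_j$ would vanish.

\emph{Step 4: the contradiction.} Write $\xi=e^q(wt^m+\text{lower terms})$ with $w\ne0$. Comparing degrees in \eqref{Jac} gives $d\cdot\deg\dot q\le1$. So $d=1$ and $\dot q=at+b$ with $a\neq0$, and the leading terms give $Aw=aw$. As $A$ is real and skew-symmetric, $a$ is purely imaginary. Because $A=B-B^T$, equation \eqref{Jac} conserves, for real $t$, the quantity
$$
\la\bar\xi,\dot\xi\ra-\la\dot{\bar\xi},\xi\ra-t\la\bar\xi,A\xi\ra
=e^{2\operatorname{Re}q}\bigl(a\la\bar w,w\ra\,t^{2m+1}+\text{lower terms}\bigr).
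$$
The right-hand side is the exponential of an affine function times a non-constant polynomial. It cannot be constant.
\end{proof}

\begin{rk}
Condition \eqref{line} does not involve the metric. It fails for the algebra of strictly triangular $4\times4$ matrices studied in \cite{MSS}: for the simple root vectors, $[e_1,[e_1,V]]=0$ but $[e_1,[e_2,e_3]]\ne0$. It also fails for the hyperbolic $(2,3,5,6)$ algebra of \cite{KVL}, with $X=e_1$. By Lemma~\ref{Lcone}, no metric on these distributions is integrable, whether left-invariant or not.
\end{rk}

\section{Growth of integrable SR-structures}\label{S5}

\begin{theorem}\label{Tgrowth}
Let an SR-structure of rank $r$ be integrable. Then at every regular point
$$
\dim\fg_k\le\frac{r(r-1)}2\ \ (k\text{ even}),\qquad
\dim\fg_k\le\frac{(r-1)(r+2)}2\ \ (k\text{ odd}).
$$
In particular, $D\le r+(s-1)(r^2-1)/2$. The first bound is attained for all $r$ and all even $k$, and the second one is attained for $r=2$.
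\end{theorem}

\begin{proof}
The dimensions are constant near a regular point. So, by Lemma~\ref{Lcone} and Theorem~\ref{Tline}, we may assume \eqref{line}. Choose $X\in V$ such that every map $\ad_X:\fg_k\to\fg_{k+1}$ has the largest possible rank. Let $\mathfrak c_k$ be the kernel of this map, and put $\fm_k=\ad_X^{k-1}V$. Then
\begin{equation}\label{max}
[V,\mathfrak c_k]\subset[X,\fg_k].
\end{equation}
Indeed, if $c\in\mathfrak c_k$ and $[Y,c]\notin[X,\fg_k]$, then $\ad_{X+\varepsilon Y}$ has larger rank on $\fg_k$ for small $\varepsilon\ne0$.

We prove by induction on $k$ that
\begin{equation}\label{struct}
[X,\fg_k]=\fm_{k+1},\qquad\fg_{k+1}=[V,\fm_k].
\end{equation}
The first equality is trivial for $k=1$. If it holds for some $k$, then $\fg_k=\fm_k+\mathfrak c_k$. By \eqref{max},
$$
\fg_{k+1}=[V,\fm_k]+[V,\mathfrak c_k]\subset[V,\fm_k]+[X,\fm_k]=[V,\fm_k].
$$
This is the second equality. It shows that $\fg_{k+1}\subset[\fm_X,\fm_X]$, so \eqref{line} gives $[X,\fg_{k+1}]=\fm_{k+2}$. The induction is complete.

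Now $\dim\fm_{k+1}\le r-1$, because $\ad_X$ annihilates $X$. By \eqref{struct}, the quotient $\fg_{k+1}/\fm_{k+1}$ is spanned by the values of the bilinear map
$$
b(Y,Z)=[Y,\ad_X^{k-1}Z]\bmod[X,\fg_k],\qquad Y,Z\in V/\R X.
$$
Modulo the image of the derivation $\ad_X$, we can move $\ad_X$ from one argument of a bracket to the other at the cost of a sign. Hence $b(Y,Z)=(-1)^kb(Z,Y)$.

If $k+1$ is even, then $b$ is skew, and $\dim\fg_{k+1}\le r-1+\binom{r-1}2=\binom r2$. If $k+1$ is odd, then $b$ is symmetric, and $\dim\fg_{k+1}\le r-1+\binom r2$. The two bounds add up to $r^2-1$, which gives the estimate for $D$. Sharpness follows from Theorem~\ref{Tloop}.
\end{proof}

For $r=2$ the theorem gives $\dim\fg_4\le1$. So no SR-structure with growth vector $(2,3,5,7,\dots)$ or $(2,3,5,8,\dots)$ is integrable. This removes the degree restrictions from Theorems 2 and 3 of \cite{KVL}.

\begin{rk}
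Let a nilpotent Lie group carry a left-invariant \emph{Riemannian} metric whose Hamiltonian is polynomially integrable. Take an orthonormal basis adapted to the lower central series, with the depths as weights. By \eqref{contr}, $\ini H$ is the Hamiltonian of the associated Carnot group. Hence the bounds of Theorem~\ref{Tgrowth} hold for the lower central factors, with $r$ the number of generators.
\end{rk}

\section{Classification of SR-structures with free second layer}\label{S6}

\begin{theorem}\label{Tclass}
Let $G$ be a Carnot group of rank $r\ge3$ with $\dim\fg_2=r(r-1)/2$. The following are equivalent.
\begin{itemize}
\item[(i)] The SR-structure on $G$ is integrable.
\item[(ii)] $[X,[Y,Z]]=0$ for all pairwise orthogonal $X,Y,Z\in V$.
\item[(iii)] $\fg\simeq\fl/J$ for a graded ideal $J\subset\fl_{\ge3}$, by an isomorphism isometric on $V$.
\end{itemize}
Moreover, if any SR-structure of rank $r\ge3$ is integrable, then its symbol satisfies \textup{(ii)} and \textup{(iii)} at every regular point where the second layer is free.
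\end{theorem}

The implication (iii)$\Rightarrow$(i) is Theorem~\ref{Tloop}. The implication (ii)$\Rightarrow$(iii) is proved in Appendix~\ref{B}. Condition (ii) is closed on the set of regular points. So, by Lemma~\ref{Lcone}, it remains to show that polynomial integrability of $G$ implies (ii). Assume that $G$ is polynomially integrable and that (ii) fails.

\subsection{\sl Contraction along a null vector.}
Formula \eqref{sphere} defines a map from the third layer of the free Lie algebra on $V$ onto $V$. Its kernel $R$ consists of the traceless tensors with Young diagram $(2,1)$. For $r\ge3$ the $O(r)$-module $R_\C$ is irreducible \cite{We}. It contains the non-zero elements $[e,[e,z]]$ with $\la e,e\ra=\la e,z\ra=0$, so it is spanned by them. It also contains the brackets in (ii). Therefore
$$
[e_+,[e_+,z]]\ne0\quad\text{in }\fg_\C
$$
for some null vector $e_+\in V_\C$ and some $z\perp e_+$.

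Choose a null vector $e_-$ with $\la e_+,e_-\ra=1$, and put $U=\{e_+,e_-\}^\perp$. We may take $z\in U$. Give $e_+$, $U$, $e_-$ the weights $1$, $0$, $-1$. Filter $\fg_\C$ by the spans of the iterated brackets of total weight at least $w$. Choose a basis adapted to the layers and to this filtration, and let $\hat\fg$ be the contraction from \S\ref{S1.3}.

The quadratic form defining $H$ has weight 0. By \eqref{contr} and Lemma~\ref{LZ}, the complex group $\hat G$ is therefore polynomially integrable. We have $\hat\fg_1=V_\C$ and $\hat\fg_2=\Lambda^2V_\C$. The top weight in $\hat\fg_3$ is 2, and the component of this weight is $[e_+,[e_+,U]]\neq0$. Take a non-zero $T\in\hat\fg_3^*$ that vanishes on the components of all other weights. Then
$$
T([e_+,[e_+,z]])=\la n,z\ra\quad(z\in U)
$$
for some non-zero $n\in U$.

\subsection{\sl The reduced system.}
Fix $m\in U$ and $\kappa\in\C$. Consider the covectors $p$ that vanish on $\hat\fg_{\ge4}$, equal $T$ on $\hat\fg_3$, and are given on $\hat\fg_2$ by
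\begin{gather*}
p([e_+,z])=\zeta\la n,z\ra,\qquad p([e_-,z])=\la m,z\ra\qquad(z\in U),\\
p([e_+,e_-])=\kappa,\qquad p([U,U])=0 .
\end{gather*}
Here $\zeta\in\C$ is variable. Such covectors exist because the second layer is free. Write $u=\alpha e_++\beta e_-+y$ with $y\in U$. Since $T$ sees only weight 2, this family is invariant under \eqref{Euler}, and on it
\begin{equation}\label{red}
\dot\zeta=\alpha,\quad\dot\alpha=\kappa\alpha-\la m,y\ra,\quad
\dot\beta=-\kappa\beta-\zeta\la n,y\ra,\quad\dot y=\alpha\zeta n+\beta m .
\end{equation}
The points with $u=0$ are equilibria of the full system on $T^*\hat G$. So Lemma~\ref{Lcm} applies to \eqref{red}, to its invariant submanifolds and to their factors. We shall find a centre manifold that is not holomorphic.

\subsection{\sl Rank $r\ge4$.}
Here $\dim U\ge2$, so $U$ is spanned by null vectors. Choose a null $m$ with $\la m,n\ra=2$, and take $\kappa=-1$. The hypersurface $\la m,y\ra=\zeta^2$ is invariant, and on it
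$$
\dot\zeta=\alpha,\qquad\dot\alpha=-\alpha-\zeta^2 .
$$
By Lemma~\ref{Lcm} at the origin, this planar system has a holomorphic invariant curve $\alpha=-\psi(\zeta)$, where $\psi=\sum_{k\ge2}\psi_k\zeta^k$. Invariance means $\psi=\zeta^2+\psi\psi'$, that is,
$$
\psi_2=1,\qquad\psi_k=\frac{k+1}2\sum_{i+j=k+1}\psi_i\psi_j\quad(k\ge3).
$$
All $\psi_k$ are positive, and $\psi_k\ge\frac{k+1}2\psi_{k-1}$. So the series diverges, which is a contradiction.

\subsection{\sl Rank $r=3$.}
Here $U$ is a line. Rescale $T$ so that $\la n,n\ra=1$, and take $m=n$ and $\kappa=0$. With $y$ regarded as a scalar, \eqref{red} becomes
$$
\dot\zeta=\alpha,\qquad\dot\alpha=-y,\qquad\dot\beta=-\zeta y,\qquad\dot y=\alpha\zeta+\beta,
$$
and $H=\alpha\beta+\frac12y^2$ is conserved. At the equilibrium $\zeta=1$, $u=0$ the eigenvalues are $0,0,\pm i\sqrt2$. The generalized kernel is $\{y=0,\ \beta=-\alpha\}$.

Lemma~\ref{Lcm} gives a holomorphic invariant surface with coordinates $(\zeta,\alpha)$, which contains the curve of equilibria $u=0$. On it
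$$
y=y_1(\zeta)\alpha+O(\alpha^2),\qquad\beta=\beta_1(\zeta)\alpha+O(\alpha^2),
$$
with $y_1(1)=0$ and $\beta_1(1)=-1$. The terms linear in $\alpha$ in the equations for $\dot y$ and $\dot\beta$ give $-y_1^2=\zeta+\beta_1$ and $y_1(\beta_1-\zeta)=0$. Hence $y_1=0$ and $\beta_1=-\zeta$, so that $-H=\zeta\alpha^2(1+O(\alpha))$.

Thus $\varepsilon=\sqrt{-H}$ is a holomorphic integral on the surface, and $(\zeta,\varepsilon)$ are coordinates there. Write $\alpha^2=h(\zeta,\varepsilon)=O(\varepsilon^2)$, and let a prime denote $\partial_\zeta$. Since $d/dt=\alpha\,\partial_\zeta$, we get $y=-h'/2$ and $\beta=-\alpha(\zeta+h''/2)$. The equation $H=-\varepsilon^2$ becomes
$$
\zeta h=\varepsilon^2+\tfrac18h'^2-\tfrac12hh''.
$$
It determines the expansion of $h$ in $\varepsilon$ uniquely. With $a_k=4k-3$ we find
\begin{gather*}
h=\sum_{k\ge1}(-1)^{k-1}d_k\,\varepsilon^{2k}\zeta^{-a_k},\qquad d_1=1,\\
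d_k=\frac18\sum_{i+j=k}d_id_j\bigl(2a_i(a_i+1)+2a_j(a_j+1)-a_ia_j\bigr).
\end{gather*}
All terms of the last sum are positive, and the term with $i=1$ shows that $d_k\ge\frac14a_{k-1}^2d_{k-1}$. So the series diverges at $\zeta=1$. This contradiction completes the proof of Theorem~\ref{Tclass}.\qed

\section{Generic and maximally symmetric SR-structures}\label{S7}

\subsection{\sl Generic distributions.}
Here ``generic'' refers to a residual set in the Whitney $C^\infty$ topology.

\begin{theorem}\label{Tgen}
Let $r\ge3$ and $D>r(r+1)/2$, or let $r=2$ and $D\ge7$. Then a generic distribution of rank $r$ on a manifold of dimension $D$ carries no integrable metric on any open subset.
\end{theorem}

\begin{proof}
For $r=2$, a generic distribution has $\dim\fg_4\ge2$ on an open dense set, and Theorem~\ref{Tgrowth} applies.

Let $r\ge3$. Call a point $x$ \emph{obstructed} if $\dim\Delta_2(x)=r(r+1)/2$ and there is a covector $\lambda$ annihilating $\Delta_2(x)$ for which the map
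$$
\Delta_x\to\Lambda^2\Delta_x^*,\qquad X\mapsto\lambda([X,[\,\cdot\,,\cdot\,]]),
$$
is injective. This is a Zariski open condition on the 2-jet of $\Delta$ at $x$.

Such jets exist. Take coordinates $x_i$ $(i\in\mathbb Z/r)$, $x_{ij}$ $(i<j)$ and $z$, and further coordinates if necessary. Let $\Delta$ be the common kernel of the forms $dx_{ij}-x_i\,dx_j$, the form $dz-\frac12\sum x_i^2\,dx_{i+1}$, and the differentials of the further coordinates. At the origin, with $\lambda=dz$, the map above sends $\partial_{x_i}$ to $dx_i\wedge dx_{i+1}$. It is injective because $r\ge3$.

By Thom's transversality theorem, the obstructed points of a generic distribution form an open dense set. So every open set contains a regular obstructed point. If some metric were integrable near this point, the symbol there would be a quotient of $\fl$, by Theorem~\ref{Tclass}. By \eqref{sphere} we would then have, for some $a\in V$,
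$$
\lambda([X,[Y,Z]])=\la X,Z\ra\la a,Y\ra-\la X,Y\ra\la a,Z\ra .
$$
This vanishes for $X=a$, and it vanishes identically if $a=0$. Either way injectivity fails.
\end{proof}

The proof gives an explicit criterion: a distribution with one obstructed point has no integrable metric near that point. The criterion is stable under $C^2$-small perturbations of the distribution.

\subsection{\sl Maximal symmetry.}
The isotropy algebra of the isometry group of a Carnot group embeds into $\mathfrak{so}(V)$, see \cite{Mo} and \cite[Appendix B]{KVL}. The structure is maximally symmetric if this algebra is all of $\mathfrak{so}(V)$.

Let $r\ne2,4$ and $s\ge2$. Then $\Lambda^2V$ is irreducible under $\mathfrak{so}(V)$, so a maximally symmetric group has free second layer. All layers of $\fl$ are irreducible as well, so its only invariant graded ideals are the $\fl_{>k}$. Theorem~\ref{Tclass} now answers the question of \cite{KVL} in these ranks: \emph{among the maximally symmetric Carnot groups of rank $r$ and step $s$, exactly one is integrable, namely the group of $\fl/\fl_{>s}$.}

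Free Carnot groups are maximally symmetric in every rank. By Theorems~\ref{Tloop}, \ref{Tgrowth} and \ref{Tclass}, the free group is integrable if and only if $s\le2$ or $(r,s)=(2,3)$. For $s\ge4$ its non-integrability is due to \cite{LS}.

\appendix

\section{Proof of Ziglin's lemma}\label{A}

Let $\nu$ denote the lowest weight of a function or a form, where $dx_j$ and $dp_j$ have the weights of $x_j$ and $p_j$. Consider the integer
$$
\delta=\nu(dI_1\wedge\dots\wedge dI_D)-\sum_j\nu(I_j)\ge0 .
$$
It vanishes exactly when the $\ini I_j$ are algebraically independent.

Suppose that $\delta>0$. Among the non-zero relations $P(\ini I_1,\dots,\ini I_D)=0$ that are homogeneous for the weights $\nu(I_j)$, choose one of least degree. Let $w$ be its weight, and choose $j$ with $\partial_jP\ne0$. By minimality $\partial_jP$ is not a relation, so $\nu(\partial_jP(I))=w-\nu(I_j)$.

Replace $I_j$ by $P(I)$. The wedge product is multiplied by $\partial_jP(I)\ne0$, and $\nu(P(I))>w$. Hence $\delta$ changes by $w-\nu(P(I))<0$. After finitely many such steps $\delta=0$.\qed

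\section{Defining relations of the loop algebra}\label{B}

Let $r\ge3$, and let $\ff$ be the graded Lie algebra generated by $V$ subject to relations (ii) of Theorem~\ref{Tclass}. We show that the natural surjection $\ff\to\fl$ is an isomorphism, which proves (ii)$\Rightarrow$(iii). This is a form of the Serre presentation of an affine Kac--Moody algebra, cf.\ \cite{GK}, but a direct proof is short.

The claim is clear in degrees 1 and 2. Suppose that it holds in all degrees less than $n$. For $i<n$, write $X_i$ ($i$ odd) and $\omega_i$ ($i$ even) for the elements of $\ff$ that correspond to $Xt^i$ and $\omega t^i$. It is enough to prove $\dim\ff_n\le\dim\fl_n$.

\emph{Odd $n$.} The layer $\ff_n$ is spanned by the brackets $[X_1,\omega_{n-1}]$. The tensors $X\otimes[Y,Z]$ with $X,Y,Z$ orthonormal span the kernel of the contraction $V\otimes\Lambda^2V\to V$. So it suffices to show that $[X_1,[Y,Z]_{n-1}]=0$ for such triples. For $n=3$ this is the defining relation.

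For $n\ge5$ put $c_i(X)=[X_i,[Y,Z]_{n-i}]$, and define $c_i(Y)$ and $c_i(Z)$ by cyclic permutation. The Jacobi identity gives $c_i(X)+c_j(Y)+c_k(Z)=0$ for odd $i,j,k$ with $i+j+k=n$. Hence $c_i(X)=a_X+ib$, and likewise for $Y$ and $Z$ with the same $b$, where
$$
a_X+a_Y+a_Z+nb=0 .
$$
Next, $[Y,Z]_{n-1}=[[X,Y]_2,[X,Z]_{n-3}]$. Bracketing this with $X_1$ gives $c_1(X)=c_3(Y)+c_{n-2}(Z)$, that is, $a_X=a_Y+a_Z+nb$. So $a_X=0$. By symmetry $a_Y=a_Z=0$, and then $b=0$.

\emph{Even $n$.} The layer $\ff_n$ is spanned by the brackets $[X_1,Y_{n-1}]$, and it suffices to show that they are skew in $X,Y$. For a unit vector $X$ put $q_i(X)=[X_i,X_{n-i}]$. Let $X,Y$ be orthonormal, and put $\omega=[X,Y]$. The identities $X_{n-1}=[Y_1,\omega_{n-2}]$ and $\omega_{n-2}=[X_i,Y_{n-2-i}]$ give
$$
q_1(X)+q_1(Y)=[\omega_2,\omega_{n-2}]=q_{i+2}(Y)-q_i(X),\qquad i=1,3,\dots,n-3 .
$$
For $i=1$ this shows that $q_1$ takes the same value on all unit vectors orthogonal to $Y$. Since $r\ge3$, any two unit vectors are orthogonal to a common $Y$, so $q_1$ is a constant $q$. Then $q_i=iq$ by induction. Finally, $q_{n-1}=-q_1$ gives $q=0$.\qed

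\end{document}
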